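\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\rr}{\mathfrak{r}}

\title[Stable implosion of converging shocks]{Stable Implosion of Converging Shock Waves in a Gas with Counter-Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guderley's self-similar solution describes a spherical or cylindrical shock that implodes into a gas of zero pressure. We study the Cauchy problem for a strong converging shock when the gas ahead has positive pressure and the flow behind is not self-similar. For the full Euler equations with adiabatic exponent close to one, we prove that for an open set of large radial data the flow stays smooth behind the shock until it reaches the center, that the velocity and the pressure become infinite, and that the rescaled flow converges to a Guderley profile independent of the data. In particular, this profile is asymptotically stable under radial perturbations. For the isentropic equations with $1\le\gamma\le 3/2$ we also obtain a stable implosion, in which the density grows like the square of the logarithm of the shock radius. The proofs use the method of characteristics in the thin layer behind the shock.
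\end{abstract}

\maketitle

\section{Introduction}

A converging shock is the classical mechanism by which a gas concentrates energy at a point. Guderley \cite{Guderley} found self-similar flows of this kind, whose exponent is selected by regularity across the last characteristic that reaches the shock; see \cite{Lazarus} for computations. Jang, Liu and Schrecker \cite{JLS} proved that such flows exist for $\gamma\in(1,3]$, and Cialdea, Shkoller and Vicol \cite{CSV} showed that they can arise from shock-free data. In these works the pressure ahead of the shock is zero. It has long been expected that a shock converging into a real gas becomes so strong that it forgets both the counter-pressure and its initial data, and approaches Guderley's flow. This is supported by the perturbation analyses of Morawetz \cite{Morawetz} and Welsh \cite{Welsh} and by the series computations of Van Dyke and Guttmann \cite{VDG}. We know of no proof, nor of a proof that a shock converging into a uniform gas of positive pressure can become unbounded at all.

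This paper addresses both questions. Let $n\in\{2,3\}$ and $k=n-1$. A radial flow with density $\rho$, pressure $p$ and \emph{inward} velocity $v$ satisfies
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\rho_t-r^{-k}(r^k\rho v)_r=0,\\
&(\rho v)_t-r^{-k}(r^k\rho v^2)_r-p_r=0,\\
&\Big(\frac{\rho v^2}{2}+\frac{p}{\gamma-1}\Big)_t-r^{-k}\Big(r^kv\Big(\frac{\rho v^2}{2}+\frac{\gamma p}{\gamma-1}\Big)\Big)_r=0 .
\end{aligned}\right.
\end{equation}
In the \emph{isentropic system} the last equation is replaced by $p=\rho^\gamma$.

The shock is $r=R(t)$, with $R(0)=1$ and speed $U=-R'>0$, and we write $U_0=U(0)$. Ahead of it the gas is at rest:
\begin{equation}\label{ahead}
(\rho,v,p)=(1,0,p_\infty)\quad\text{for } r<R(t),
\end{equation}
where $p_\infty\geq0$, and $p_\infty=1$ in the isentropic case. The subscript $\sh$ denotes the trace from $r>R(t)$. The Rankine--Hugoniot and entropy conditions are
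\begin{equation}\label{RH}
\rho_\sh(U-v_\sh)=U,\qquad p_\sh-p_\infty=Uv_\sh>0,
\end{equation}
together with, for the full system only,
\begin{equation}\label{RH2}
\frac1{\rho_\sh}=\frac{\mu+\zeta}{1+\mu\zeta},\qquad\text{where }\ \mu=\frac{\gamma-1}{\gamma+1},\quad \zeta=\frac{p_\infty}{p_\sh}.
\end{equation}
We call initial data on $r\ge1$ \emph{admissible} if they are smooth, have $\rho,p>0$, equal a constant state at rest for large $r$, and satisfy the shock conditions at $r=1$ with the compatibility conditions of all orders. Our problem is to find $R(t)$ and a smooth flow in $r\geq R(t)$ up to the time when $R$ vanishes.

Set
\begin{equation}\label{defs}
c=\sqrt{\frac{\gamma p}{\rho}},\quad P=\log p,\quad S=\frac P\gamma-\log\rho,\quad A=v_r+\frac c\gamma P_r,\quad B=v_r-\frac c\gamma P_r .
\end{equation}
Thus $A$ and $B$ measure compression in the incoming and outgoing acoustic waves. We also use the mass label $q$ and the Mach number $h$ of the shock relative to the gas behind it:
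\begin{equation}\label{qh}
q^n=n\int_0^r\rho(r',t)\,r'^{\,k}\,\dif r',\qquad h=\frac{U-v_\sh}{c_\sh}\in(0,1).
\end{equation}

Unbounded radial flows with positive pressure are known in other settings. Jenssen and Tsikkou \cite{JT1,JT2}, motivated by the vanishing pressure in Guderley's solution, constructed continuous self-similar implosions. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed smooth ones. For more recent work on self-similar implosions and explosions see \cite{CCSV,LSRBB} and the references there. For \emph{expanding} shocks, global results for piston problems can be found in \cite{CLPZ,HLZ,ZYZ}.

Our method comes from the work of Hu, Li and Zhang \cite{HLZ} on the inverse problem for an expanding piston. They reconstruct the flow from the shock along characteristics. They observe that when the compression ratio is large, the thinness of the shock layer outweighs the smallness of the sound speed. It can then replace smallness of the data in scale-invariant derivative estimates; see also \cite{HuQu}. For a converging shock this idea is used as follows.

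\textbf{(1)} The compression ratio is of order $h^{-2}$, and $c_\sh/U$ is of order $h$. Only a layer of relative thickness $O(h)$ can influence the shock. There the geometric rate $c/r$ is small compared with the collapse rate $U/R$. For the full system, $h$ is small when the shock is strong and $\gamma$ is close to one, which is the Newtonian limit of hypersonic theory \cite{Chernyi}.

\textbf{(2)} In contrast with \cite{HLZ}, incoming characteristics may stay in the layer for arbitrarily long logarithmic times, and the outgoing wave is not small. However, that wave is a rarefaction, and the weight $R/U$ damps both $A$ and $B$. The entropy gradient is not small near the shock either, but characteristics cross that region so quickly that its effect is $O(\sqrt\mu\,|\log\mu|)$.

\textbf{(3)} Once the incoming wave is known, every other quantity can be reconstructed from the shock outward, as in an inverse problem. The reconstructed flow feeds back on the incoming wave with a small factor. This gives a contraction, and hence self-similarity in the limit, with no spectral analysis.

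\begin{definition}\label{defG}
A \emph{Guderley profile} with exponent $\kappa_G>0$ is a triple $(\bar\rho,\bar v,\bar p)$, analytic on an interval $[1,x_G]$, with the following properties. For $R=(-t)^{1/(1+\kappa_G)}$ and $U=-R'$, the flow $(\rho,v,p)=(\bar\rho,U\bar v,U^2\bar p)(r/R)$ satisfies \eqref{euler}--\eqref{RH2} with $p_\infty=0$. Moreover, for some $x_0\in(1,x_G)$ the curve $r=x_0R(t)$ is a characteristic of speed $-v-c$.
\end{definition}

Our main results are the following.

\begin{theorem}\label{thm1}
For every $L\ge10$ there is $\epsilon>0$ with the following property. Let $1<\gamma<1+\epsilon$, and let admissible data for the full system satisfy, for $1\le r\le r'$,
\begin{gather*}
\text{\rm(A1)}\ \ 0\le p_\infty<\epsilon\, p_\sh;\qquad
\text{\rm(A2)}\ \ |A|<\tfrac14U_0,\quad -LU_0<B<\tfrac14U_0;\\
\text{\rm(A3)}\ \ |q\,\partial_qS|<L\sqrt\mu,\quad S(r')<S(r)+L .
\end{gather*}
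\begin{enumerate}
\item[(i)] There is a unique solution that is smooth in $r\ge R(t)$, $0\le t<T$, where $T\le1/U_0$ and $R(t)\to0$ as $t\to T$. It satisfies $U\ge U_0R^{-\sqrt\mu/4}$, so that $v_\sh$ and $p_\sh$ tend to infinity. Moreover,
\begin{equation}\label{CCW}
-\frac{\dif\log U}{\dif\log R}=h\Big(k+O\big(\sqrt R+h+\sqrt\mu\,|\log\mu|\big)\Big).
\end{equation}
\item[(ii)] There is a Guderley profile, independent of the data and of $p_\infty$, with exponent $\kappa_G=k\sqrt\mu+O(\mu|\log\mu|)$, such that
\begin{equation}\label{conv}
\big|UR^{\kappa_G}-\Theta\big|+\sup_{1\le x\le x_G}\Big|\Big(\rho,\frac vU,\frac p{U^2}\Big)(xR(t),t)-(\bar\rho,\bar v,\bar p)(x)\Big|\le CR(t)^{\sqrt\mu/2}
\end{equation}
for $t$ close to $T$. Here $\Theta,C>0$ depend on $\gamma$ and the data.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
For every $L\geq10$ there is $\epsilon>0$ with the following property. Let $1\le\gamma\le3/2$, and let admissible data for the isentropic system satisfy, for $r\ge1$,
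\begin{gather*}
\text{\rm(B1)}\ \ \rho_\sh>1/\epsilon;\qquad
\text{\rm(B2)}\ \ -\tfrac1{30}U_0<A<\tfrac23U_0,\quad -7U_0<B<\tfrac1{30}U_0;\\
\text{\rm(B3)}\ \ c<Lc_\sh,\quad v>-c_\sh .
\end{gather*}
Then there is a unique solution that is smooth in $r\ge R(t)$, $0\le t<T$, where $T\le1/U_0$ and $R(t)\to0$ as $t\to T$. It satisfies
\begin{equation}\label{logblow}
\tfrac12|\log R|\le\sqrt{\rho_\sh(t)}-\sqrt{\rho_\sh(0)}\le3|\log R|,\qquad U=\rho_\sh^{\gamma/2}\big(1+O(\rho_\sh^{-1})\big).
\end{equation}
\end{theorem}

The hypotheses are open $C^1$ conditions on admissible data, and they do not require closeness to a self-similar flow; see Remarks \ref{remdata} and \ref{remG}. Formula \eqref{CCW} justifies, to leading order, the Chester--Chisnell--Whitham rule \cite{Whitham}. Theorem \ref{thm2} includes air, $\gamma=7/5$. In Theorem \ref{thm1} we do not compute $\epsilon$, and the case of general $\gamma$ remains open. We do not treat non-radial perturbations or the reflected shock.

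The paper is arranged as follows. Section 2 derives the equations along characteristics. Section 3 expands the shock conditions for small $h$. Section 4 contains the a priori estimates, and Section 5 the contraction argument. The theorems are proved in Section 6.

Throughout, $K$ and the constants in $O(\cdot)$ depend only on $n$ and $L$, and $\epsilon$ is small in terms of $n$ and $L$.

\section{Equations along the characteristics}

We use the classical local theory for a Lax shock in one space variable in the following form; see \cite{LiYu} and also \cite{Metivier}.

\begin{lemma}\label{local}
For either system, admissible data determine a unique maximal solution on an interval $[0,T)$ that is smooth in $r\ge R(t)$. Locally uniformly in $t$, it is a constant state at rest for large $r$. If $T<\infty$, at least one of the following fails on $[0,T)$: $R$ is bounded away from zero; $h$ stays in a compact subset of $(0,1)$; the functions $v,P,S$ and their first $r$-derivatives are bounded.
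\end{lemma}

Put $\beta=\frac{\gamma-1}2$, $\theta=\frac{\gamma+1}4$ and $\vartheta=\frac{3-\gamma}4$, so that $\theta+\vartheta=1$. Define
\[
D=\partial_t-v\partial_r,\quad Z=-c\,\partial_r,\quad D_\pm=D\pm Z,\qquad N=ZS,\quad E=\frac{kv}r,\quad F=\frac{kc}r .
\]
The integral curves of $D_+$ are the \emph{incoming} characteristics, which overtake the shock. Those of $D_-$ are the \emph{outgoing} ones. With $V=\frac12(A+B)=v_r$ and $W=\frac12(B-A)$, smooth flows satisfy
\begin{equation}\label{smooth}
DP=\gamma(V+E),\quad ZP=\gamma W,\quad Dv=-cW,\quad Zv=-cV,\quad DS=0 .
\end{equation}
In the isentropic case $S\equiv0$. The next lemma gives Riccati equations of the type introduced by Lax \cite{Lax}; for their use in expanding radial flows see \cite{CEH}.

\begin{lemma}\label{riccati}
Let $\ell=2\theta V+\beta E$. Then $[D,Z]=\ell Z$ and
\begin{equation}\label{AB}
\left\{\begin{aligned}
D_+A&=\Phi_+:=A(\theta A+\vartheta B)+\big(\tfrac12N-\beta E\big)W+F\big(V-\tfrac1kE\big),\\
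D_-B&=\Phi_-:=B(\theta B+\vartheta A)+\big(\tfrac12N+\beta E\big)W-F\big(V-\tfrac1kE\big).
\end{aligned}\right.
\end{equation}
Moreover $DN=\ell N$, and
\begin{equation}\label{EF}
\begin{aligned}
DE&=\tfrac1kE^2-FW,& ZE&=F\big(\tfrac1kE-V\big),\\
DF&=F\big(\beta(V+E)+\tfrac1kE\big),\qquad& ZF&=F\big(\beta W+\tfrac12N+\tfrac1kF\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Since $\log c=\frac\beta\gamma P+\frac12S+\text{const}$, we have
\begin{equation}\label{logc}
D\log c=\beta(V+E),\qquad Z\log c=\beta W+\tfrac12N .
\end{equation}
Hence $[D,Z]=(D\log c+v_r)Z=\ell Z$, which gives $DN=\ell N$. The formulas \eqref{EF} follow from \eqref{smooth}, \eqref{logc}, $Dr=-v$ and $Zr=-c$. Next, $DV=(Dv)_r+V^2$ and $\gamma DW=ZDP+\ell ZP$, that is,
\[
DV-ZW=V^2+\big(\beta W+\tfrac12N\big)W,\qquad DW-ZV=ZE+\ell W .
\]
The difference of these identities is $D_+A=\Phi_+$, and their sum is $D_-B=\Phi_-$.
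\end{proof}

We now pass to scale-invariant variables. Let
\[
s=-\log R,\qquad \omega=\frac UR=\frac{\dif s}{\dif t},\qquad \kappa=\frac{\dif\log U}{\dif s},\qquad (a,b,e,f)=\frac{(A,B,E,F)}\omega ,
\]
so that $\dif\omega/\dif s=(1+\kappa)\omega$. Let also
\[
\xi=\log\frac qR\ge0,\qquad \chi=\frac{\rho c\,r^k}{\omega q^n},\qquad g=-q\,\partial_qS .
\]
The shock is $\xi=0$, and $\chi=1/h$ there. Since $Dq=0$, in the coordinates $(s,\xi)$ we have
\begin{equation}\label{ops}
D=\omega(\partial_s+\partial_\xi),\qquad Z=-\omega\chi\,\partial_\xi,\qquad N=\omega g\chi,\qquad g=g(s-\xi).
\end{equation}
Thus \eqref{AB} becomes
\begin{equation}\label{ab}
\left\{\begin{aligned}
a_s+(1-\chi)a_\xi&=-d_+a+\rr_+,\qquad& d_+&=1+\kappa-\theta a-\vartheta b,\\
b_s+(1+\chi)b_\xi&=-d_-b+\rr_-,& d_-&=1+\kappa-\theta b-\vartheta a,
\end{aligned}\right.
\end{equation}
where
\[
\rr_\pm=\Big(\frac{g\chi}4\mp\frac{\beta e}2\Big)(b-a)\pm f\Big(\frac{a+b}2-\frac ek\Big).
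\]
From $Z\log(\rho c\,r^k)=2\theta W-\frac12N-F$ we obtain
\begin{equation}\label{chi}
\chi_\xi=-\big(n-\tfrac12g\big)\chi+\theta(a-b)+f .
\end{equation}
Because $1-\chi<0$ on the shock, a backward incoming characteristic never meets the shock and reaches $s=0$. A backward outgoing characteristic reaches either $s=0$ or the shock.

\begin{lemma}\label{duhamel}
Let $\varphi'=-d\,\varphi+\rr$ on $[s',s]$ with $d\ge\frac12$. Suppose that $\int_I|\rr|\le M\ee^{(s-\sigma)/4}$ for every interval $I=[\sigma,\sigma']\subset[s',s]$ of length at most one. Then
\[
\varphi(s)=\varsigma\,\varphi(s')+O(M)\quad\text{with}\quad 0<\varsigma\le\ee^{-(s-s')/2}.
\]
\end{lemma}

\begin{proof}
Apply Duhamel's formula, split $[s',s]$ into unit intervals starting from $s$, and sum the series $\sum_i\ee^{-i/2}\ee^{(i+1)/4}$.
\end{proof}

\section{Asymptotic expansion on the shock}

Along the shock curve, $v_\sh$ is a function of $P_\sh$. Define $j$ and $X$ by
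\[
\frac{\gamma}{c_\sh}\frac{\dif v_\sh}{\dif P_\sh}=\frac jh,\qquad X=\frac1\gamma\frac{\dif P_\sh}{\dif s}.
\]
For the full system, \eqref{RH} and \eqref{RH2} give, at $\xi=0$,
\begin{equation}\label{fullRH}
\begin{gathered}
U^2=\frac{1+\mu\zeta}{1-\mu}\,p_\sh,\qquad h^2=\frac{\mu+\zeta}{1+\mu},\qquad j=\frac{1+(1+2\mu)\zeta}{2(1+\mu\zeta)},\\
e=\frac{k(1-\mu)(1-\zeta)}{1+\mu\zeta},\qquad f=\frac{k(1+\mu)h}{1+\mu\zeta}.
\end{gathered}
\end{equation}
Since $\dif\zeta/\dif s=-\gamma X\zeta$, differentiating $\log U$ and $S_\sh$ gives
\begin{equation}\label{kg}
\kappa=\frac{\gamma X}{2(1+\mu\zeta)},\qquad g|_{\xi=0}=\frac{\mu(1-\zeta)^2X}{(\mu+\zeta)(1+\mu\zeta)} .
\end{equation}
For the isentropic system, with $\tau=1/\rho_\sh$,
\begin{equation}\label{isRH}
U^2=\frac{p_\sh-1}{1-\tau},\qquad v_\sh^2=(p_\sh-1)(1-\tau),\qquad h^2=\frac{\tau(1-\tau^\gamma)}{\gamma(1-\tau)} .
\end{equation}

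\begin{lemma}\label{shock}
For both systems, on the shock,
\begin{equation}\label{bc}
X=\frac{h\,\big(e+(1-h)a\big)}{h+j},\qquad (1+h)b=\Big(1-\frac jh\Big)X-e .
\end{equation}
If $h$ is small and $|a|\le1$, then $f=O(h)$ and
\begin{equation}\label{expand}
X=2h\big(k+a+O(h)\big),\qquad \kappa=\gamma h\big(k+a+O(h)\big),\qquad b=-2k-a+O(h).
\end{equation}
\end{lemma}

\begin{proof}
The derivative along the shock is $\partial_t-U\partial_r=D+hZ$. Applying it to $P$ and $v$ and using \eqref{smooth}, we get
\[
X=e+\frac{(1-h)a+(1+h)b}2,\qquad \frac jhX=\frac{(1-h)a-(1+h)b}2 .
\]
Adding and subtracting gives \eqref{bc}.

We claim that $j=\frac12+O(h^2)$, $e=k+O(h^2)$, $f=O(h)$ and $\kappa=\gamma X(\frac12+O(h^2))$. For the full system this is clear from \eqref{fullRH} and \eqref{kg}, as $\mu+\zeta\le2h^2$. For the isentropic system, \eqref{isRH} shows that $\gamma h^2=\tau(1+O(\tau))$ and that the logarithmic derivatives of $U$ and $v_\sh$ with respect to $P_\sh$ are $\frac12+O(\tau)$. Also $\gamma hv_\sh/c_\sh=1-\tau^\gamma$, $e=k(1-\tau)$ and $f=k\tau/h$. This proves the claim, and \eqref{expand} follows.
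\end{proof}

For the full system with $h$ small and $|a|\le\frac12$, we have $\mu=O(h^2)$ and $h^2\ge\mu/(1+\mu)$. So \eqref{kg} and \eqref{expand} give
\begin{equation}\label{signs}
\kappa\ge\frac h3\ge\frac{\sqrt\mu}4,\qquad 0<g\le6\sqrt\mu,\qquad -5\le b\le-1\qquad\text{on the shock.}
\end{equation}

\begin{remark}\label{remdata}
Data satisfying the hypotheses of either theorem can be produced by the local inverse problem. Prescribe a smooth $R(t)$ near $t=0$ such that (A1), respectively (B1), holds. The shock conditions give Cauchy data on the non-characteristic curve $r=R(t)$, and hence a local smooth solution. Its trace on $t=0$ is compatible to all orders. By \eqref{bc} we can choose $R''(0)$ so that $a=0$ at $r=1$. Then $b=-2k+O(h)$ there, and $0<g\le6\sqrt\mu$ for the full system. Multiply the $r$-derivatives of $v,P,S$ by a cut-off function that equals one near $r=1$ and has sufficiently short support. Further out, let $v$ decrease to zero with a small slope while $P$ and $S$ stay constant. The resulting data satisfy (A2)--(A3), respectively (B2)--(B3).
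\end{remark}

\section{A priori estimates up to the collapse}

For the full system we write
\[
\eta=\sqrt\mu\,\log\frac1\mu,\qquad \lambda=\frac{\sqrt\mu}2 .
\]

\begin{lemma}[$C^1$ estimates for the full system]\label{C1}
Assume the hypotheses of Theorem \ref{thm1}. Suppose that the solution exists for $0\le s\le s_1$ and satisfies there
\begin{equation}\label{boot}
|a|\le\tfrac12,\qquad -L-1\le b\le\tfrac12 .
\end{equation}
Then \eqref{signs} holds, and for $0\le s\le s_1$, with $h=h(s)$,
\begin{gather}
\zeta\le\epsilon\,\ee^{-\lambda s},\quad |g|\le L\sqrt\mu,\quad |e|\le K,\quad 0<f\le Kh,\quad \chi\le K+2\mu^{-1/2}\ee^{-\xi},\label{coef}\\
|a|\le\tfrac14\ee^{-s/2}+K(h+\eta),\qquad -L-K(h+\eta)\le b\le\tfrac14\ee^{-s/2}+K(h+\eta).\label{better}
\end{gather}
Moreover, along any incoming or outgoing characteristic,
\begin{equation}\label{strip}
\int_I\sqrt\mu\,\chi\,\dif s\le K\eta\qquad\text{whenever }|I|\le1 .
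\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1:} (The shock). As long as $h$ is small, $X>0$ by \eqref{expand}. So $\zeta$ and $h$ do not increase, $h\le\sqrt{2\epsilon}$ throughout, and \eqref{signs} holds. Since $\gamma X\ge2\kappa\ge\lambda$, the bound on $\zeta$ follows. Also $|\dif\log h/\dif s|\le\gamma X/2\le\frac14$, so
\begin{equation}\label{hslow}
h(\sigma)\le h(s)\,\ee^{(s-\sigma)/4}\qquad(\sigma\le s).
\end{equation}
The function $g$ is constant on particle paths. Hence $|g|\le L\sqrt\mu$ by (A3) and \eqref{signs}. Since $g>0$ for the particles that have crossed the shock, the inequality $S(r')\le S(r)+L$ for $r'\ge r\geq R$ persists.

\textbf{Step 2:} (The coefficients). By \eqref{boot}, $|v_r|\le K\omega$. As $0<v_\sh<\omega R$, this gives $|v|\le K\omega r$, that is, $|e|\le K$. By \eqref{logc},
\[
\partial_r\big(c\,\ee^{-S/2}\big)=\tfrac12\beta\omega(a-b)\,\ee^{-S/2}.
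\]
Integrating from the shock and using Step 1, we find
\[
c\le\ee^{L/2}\big(c_\sh+K\mu\omega(r-R)\big)\le Kh\,\omega r .
\]
Thus $f\le Kh$. In \eqref{chi} we now have $n-g/2\ge1$ and a bounded source, while $\chi=1/h\le2\mu^{-1/2}$ at $\xi=0$. This completes \eqref{coef}.

\textbf{Step 3:} (Crossing the layer). Let $\xi_1=\log(2\mu^{-1/2})$ and $\psi=\min\{\xi,\xi_1\}$. Where $\xi\ge\xi_1$, we have $\chi\le K$. Where $\xi<\xi_1$, we have $\dif\psi/\dif s=1-\chi$ on incoming characteristics and $\dif\psi/\dif s=1+\chi$ on outgoing ones. So, almost everywhere,
\[
\chi\le K-\frac{\dif\psi}{\dif s}\quad\text{(incoming)},\qquad \chi\le K+\frac{\dif\psi}{\dif s}\quad\text{(outgoing)} .
\]
As $0\le\psi\le\xi_1$, integration gives \eqref{strip}.

\textbf{Step 4:} (The gradients). By \eqref{boot}, $\kappa>0$ and $\theta+\vartheta=1$, we have $d_\pm\ge\frac12$. By \eqref{coef}, $|\rr_\pm|\le K(h+\sqrt\mu\,\chi)$. In view of \eqref{strip} and \eqref{hslow}, Lemma \ref{duhamel} applies to \eqref{ab} with $M=K(h(s)+\eta)$. For $a$ we integrate from $s=0$, where $|a|<\frac14$. For $b$ we integrate either from $s=0$, where $-L<b<\frac14$, or from the shock, where $-5\le b\le-1$. This proves \eqref{better}.
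\end{proof}

In the isentropic system $\beta$ need not be small. We use an invariant rectangle instead of a perturbation argument.

\begin{lemma}[$C^1$ estimates for the isentropic system]\label{C1is}
Assume the hypotheses of Theorem \ref{thm2}, and let $\iota=\frac1{30}$. As long as the solution exists, $\rho_\sh$ increases, $|e|\le K$, and
\begin{equation}\label{box}
-\iota<a<\tfrac23,\qquad -7<b<\iota .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the non-strict form of \eqref{box} holds for $0\le s\le s_1$. We show that the inequalities are then strict at $s=s_1$. This suffices, because $a$ and $b$ vanish for large $r$. Let $h_0=h(0)$. By \eqref{expand} and \eqref{isRH}, $\rho_\sh$ increases, $h\le2h_0$ and $0<\kappa\le Kh_0$.

\textbf{Step 1:} (Bounds on $e$ and $f$). Put $x=r/R$. From $v_r\le\frac7{20}\omega$ and $v_\sh<\omega R$ we get
\begin{equation}\label{eup}
\frac ek\le\frac7{20}+\frac{13}{20x}\le1 .
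\end{equation}
Let a prime denote $\dif/\dif s$ along particle paths. Then $x'=x(1-e/k)\ge\frac{13}{20}(x-1)$, so
\[
\big(\log(1-1/x)\big)'\ge\frac{13}{20x}\qquad(x>1).
\]
By \eqref{EF}, \eqref{eup}, $\beta\le\frac14$ and $k\le2$,
\[
(\log f)'=\beta\Big(\frac{a+b}2+e\Big)+\frac ek-1-\kappa\le-\frac{31}{80}+\frac{39}{40x}\le\frac{47}{80x}.
\]
Since $\frac{47}{80}<\frac{10}{11}\cdot\frac{13}{20}$, the quantity $f\,(1-1/x)^{-10/11}$ does not increase along particle paths.

For $x\le1+h_0$ we have $f\le Kh_0$, because $|c_r|\le K\omega$ and $f=O(h)$ on the shock. At $s=0$ we have $f\le Kh_0$ everywhere, by (B3). A particle with $x>1+h_0$ can be traced back to $x=1+h_0$, or to a point with $s=0$ and $x\ge1+h_0$. Therefore
\[
f\le Kh_0^{1/11}\quad\text{everywhere.}
\]
By \eqref{EF} again, $e'\ge-(1+\kappa)e-Kf$. Also $e>0$ on the shock, and $e\ge-Kh_0$ at $s=0$ by (B3). Hence $-Kh_0^{1/11}\le e\le k$.

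\textbf{Step 2:} (The rectangle). Let $\varpi=\frac12\beta\max\{e,0\}\in[0,\frac14]$. Up to errors $O(h_0^{1/11})$, the right-hand sides of \eqref{ab} are $G(a,b)$ and $G(b,a)$, where
\[
G(a,b)=-a+\theta a^2+\vartheta ab+\varpi(a-b),\qquad \theta\in[\tfrac12,\tfrac58],\quad\vartheta\in[\tfrac38,\tfrac12].
\]
On the sides of the closed rectangle, using $0\le\frac23\vartheta-\varpi\le\frac13$ in the first line, we have
\begin{align*}
G(\tfrac23,b)&\le-\tfrac23+\tfrac5{18}+\tfrac16+\tfrac\iota3<0,&
G(-\iota,b)&\ge\iota-\tfrac12\iota^2-\tfrac12\iota>0,\\
G(\iota,a)&\le-\iota+\tfrac58\iota^2+\tfrac13\iota+\tfrac12\iota<0,&
G(-7,a)&\ge7+\tfrac{49}2-\tfrac73-\tfrac{23}{12}>0 .
\end{align*}
For small $\epsilon$ the errors do not change these signs. If equality held in \eqref{box} at some point with $s=s_1>0$, the corresponding bound would be violated slightly earlier on the characteristic through that point. The only point without a backward characteristic is the shock point for $b$, and there $b=-2k-a+O(h)\in(-7,\iota)$.
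\end{proof}

From here to the end of Section 5 we consider a solution of the full system, under the hypotheses of Theorem \ref{thm1}, that exists and satisfies \eqref{boot} for all $s\ge0$.

\begin{lemma}[Second-order estimates]\label{C2}
There is $s_0$, depending on the solution, such that for $s\ge s_0$ and $\xi\ge0$,
\begin{gather}
\zeta\le\mu\,\ee^{-\lambda(s-s_0)},\qquad f\le K\sqrt\mu,\qquad |a|\le K\eta,\qquad b\le K\eta,\label{late}\\
\chi|a_\xi|\le K(\eta+\sqrt\mu\,\chi),\qquad \chi|b_\xi|\le K.\label{second}
\end{gather}
\end{lemma}

\begin{proof}
For large $s_0$, \eqref{late} follows from Lemma \ref{C1}, since $\zeta\le\mu$ implies $h\le\sqrt{2\mu}$. Let $m=\eta+\sqrt\mu\,\chi$, which is bounded by $K$, and put $a_1=DA/\omega^2$, $b_1=DB/\omega^2$. We differentiate along particle paths, because this produces no second derivative of $S$. From \eqref{AB} and $[D,Z]=\ell Z$,
\[
D_+DA=D\Phi_++\ell\,(DA-\Phi_+),\qquad D_-DB=D\Phi_-+\ell\,(DB-\Phi_-).
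\]
By Lemma \ref{riccati}, \eqref{coef} and \eqref{late},
\[
DN=O(m\omega^2),\quad DE=O(\omega^2),\quad DF=O(m\omega^2),\quad \Phi_+=O(m\omega^2),\quad \Phi_-=O(\omega^2).
\]
Moreover $\partial_E\Phi_\pm$ and $\partial_B\Phi_+$ are $O(m\omega)$, and $\ell/\omega=\theta b+O(m)$. Hence, along incoming and outgoing characteristics respectively,
\begin{equation}\label{a1b1}
\begin{aligned}
\frac{\dif a_1}{\dif s}&=-(2+2\kappa-b)\,a_1+O(m)\big(1+|a_1|+|b_1|\big),\\
\frac{\dif b_1}{\dif s}&=-(2+2\kappa-3\theta b)\,b_1+O(m)|b_1|+O(1)\big(1+|a_1|\big).
\end{aligned}
\end{equation}
Both damping coefficients exceed one.

On the shock, \eqref{bc} and \eqref{fullRH} express $b$ as a function of $(a,\zeta)$ with $|\partial_ab|+|\zeta\partial_\zeta b|\le K$. Also
\[
(D+hZ)A=(1-h)DA+h\Phi_+,\qquad (D+hZ)B=(1+h)DB-h\Phi_- .
\]
Differentiating the boundary relation therefore gives $|b_1|\le K(1+|a_1|)$ on the shock.

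Let $M_a$ and $M_b$ be the suprema of $|a_1|$ and $|b_1|$ over $s_0\le s\le s_1$, $\xi\ge0$. They are finite. Lemma \ref{duhamel}, \eqref{strip} and \eqref{a1b1} give
\begin{equation}\label{MM}
M_a\le C_0+K\eta(1+M_a+M_b),\qquad M_b\le C_0+K(1+M_a)+K\eta M_b,
\end{equation}
where $C_0$ bounds $|a_1|+|b_1|$ at $s=s_0$. For small $\eta$, this bounds $M_a$ and $M_b$ independently of $s_1$.

Now repeat the estimate at time $s$, integrating from time $s/2$ or from the shock. The contribution of time $s/2$ tends to zero. So the upper limits of $\sup_\xi|a_1|$ and $\sup_\xi|b_1|$ as $s\to\infty$ satisfy \eqref{MM} with $C_0=0$. After increasing $s_0$, we obtain $|a_1|\le K\eta$ and $|b_1|\le K$ for $s\geq s_0$. Since $ZA=\Phi_+-DA$ and $ZB=DB-\Phi_-$, \eqref{second} follows.
\end{proof}

\section{Convergence to a self-similar flow}

We stretch the layer behind the shock by setting
\[
y=\sqrt\mu\,\ee^{n\xi},\qquad w=y\chi ,
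\]
and we work in $\sqrt\mu\le y\le6$. This is the range $0\le\xi\le s_*:=\frac1n\log(6/\sqrt\mu)$. Note that $\lambda s_*\le1$. We replace $s$ by $s-s_0-s_*$, so that Lemma \ref{C2} holds for $s\ge-s_*$ and $\zeta\le\mu\ee^{-\lambda s}$ for $s\geq0$. By \eqref{EF} and \eqref{ops}--\eqref{chi},
\begin{equation}\label{sys}
\left\{\begin{aligned}
&a_s+n(y-w)a_y=-d_+a+\rr_+,\\
&b_s+n(y+w)b_y=-d_-b+\rr_-,\\
&n\,w_y=\frac{gw}{2y}+\theta(a-b)+f,\\
&n\,w\,e_y=f\Big(\frac{a+b}2-\frac ek\Big),\\
&n\,w\,f_y=-f\Big(\frac{\beta(b-a)}2+\frac{gw}{2y}+\frac fk\Big),
\end{aligned}\right.
\end{equation}
where $\chi=w/y$ in $\rr_\pm$.

\begin{lemma}\label{layer}
For $s\ge0$ and $\sqrt\mu\le y\le6$, with $m=\eta+\sqrt\mu/y$,
\begin{equation}\label{lay}
-2k-K\eta\le b\le K\eta,\qquad \tfrac12\le w\le\tfrac65+\tfrac23y,\qquad |a_y|\le Km,\qquad |b_y|\le K .
\end{equation}
Backward incoming characteristics stay in this range of $y$, and along them $\int_Im\,\dif s\le K\eta$ for $|I|\le1$.
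\end{lemma}

\begin{proof}
On an outgoing characteristic $\dif\xi/\dif s\ge1$. So the one through $(s,y)$ leaves the shock at a time not earlier than $s-s_*$, where $b=-2k+O(\eta)$. Lemma \ref{duhamel} gives the bounds on $b$. Consequently
\begin{equation}\label{src}
-K\eta\le\theta(a-b)+f\le k+K\eta .
\end{equation}
On the shock $w=\sqrt\mu/h\in[2^{-1/2},(1+\mu)^{1/2}]$. Also $\int_{\sqrt\mu}^6|g|\,\dif y/y\le K\eta$ and $k/n\le\frac23$. Solving the linear equation for $w$ in \eqref{sys} gives the bounds on $w$. The derivative bounds follow from \eqref{second}, because $\chi\partial_\xi=nw\partial_y$.

Finally, $y-w<0$ at $y=\sqrt\mu$ and $y-w>0$ at $y=6$, so backward incoming characteristics cannot leave. The last assertion follows from \eqref{strip}, as $1/y\le2\chi$.
\end{proof}

\begin{lemma}[Contraction]\label{contr}
Consider two such solutions with the same $n,\gamma,L$, each with its own $p_\infty$ and its own origin of $s$. Denote the second by tildes and their difference at the same $(s,y)$ by hats. Then, for $s\ge0$ and $\sqrt\mu\le y\le6$,
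\begin{equation}\label{diff}
|\hat a|+|\hat b|+|\hat w|+|\hat e|+\mu^{-1/2}\big(|\hat f|+|\hat g|+|\hat\kappa|\big)\le K\ee^{-\lambda s}.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side is bounded by $K$, so \eqref{diff} holds for $s\le s_*$. Fix $s_1>s_*$ and define
\[
\mathcal A=1+\sup_{0\le s\le s_1}\sup_y\ee^{\lambda s}|\hat a|,\qquad
\mathcal B(y)=\sup_{0\le s\le s_1}\ee^{\lambda s}\big(|\hat b|+|\hat w|+|\hat e|+\mu^{-1/2}|\hat f|\big).
\]

\textbf{Step 1:} (From the shock outward). By \eqref{fullRH}, \eqref{kg} and \eqref{bc}, the values on the shock of $b$, $w$, $e$ and of $\mu^{-1/2}(f,g,\kappa)$ are functions of $(a,\zeta/\mu)\in[-\frac12,\frac12]\times[0,1]$ with derivatives bounded by $K$. Since $|\hat\zeta|/\mu\le\ee^{-\lambda s}$, it follows that $\mathcal B(\sqrt\mu)\le K\mathcal A$. Since $g$ depends only on $s-\xi$ and $\lambda s_*\le1$, it also follows that
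\begin{equation}\label{gk}
|\hat g|+|\hat\kappa|\le K\sqrt\mu\,\mathcal A\,\ee^{-\lambda s}\qquad(0\le s\le s_1,\ \sqrt\mu\le y\le6).
\end{equation}
Subtract the last four equations of \eqref{sys} for the two solutions. The equation for $\hat b$ acquires the term $-n\hat w\tilde b_y$. By \eqref{lay}, \eqref{gk}, $f\le K\sqrt\mu$ and $\sqrt\mu/y\le1$,
\[
\big|\hat b_s+n(y+w)\hat b_y\big|+|\hat w_y|+|\hat e_y|+\mu^{-1/2}|\hat f_y|\le K\big(\mathcal A+\mathcal B(y)\big)\ee^{-\lambda s}.
\]
For $s\ge s_*$ we integrate from the shock. For $\hat w,\hat e,\hat f$ we keep $s$ fixed. For $\hat b$ we follow the outgoing characteristic of the first solution, on which $\dif y/\dif s\ge1$ and $s$ changes by at most $s_*$. We obtain
\[
\mathcal B(y)\le K\mathcal A+K\int_{\sqrt\mu}^y\mathcal B(y')\,\dif y' ,
\]
and Gronwall's inequality gives $\mathcal B\le K\mathcal A$.

\textbf{Step 2:} (Back to the shock). The first equation of \eqref{sys} gives
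\[
\hat a_s+n(y-w)\hat a_y=-d_+\hat a+n\hat w\,\tilde a_y-\hat d_+\tilde a+\hat\rr_+ .
\]
Here $|\tilde a_y|+|\tilde a|\le Km$, and
\[
|\hat\rr_+|\le Km\big(|\hat a|+|\hat b|+|\hat w|+|\hat e|\big)+K\big(|\hat g|/y+|\hat f|\big).
\]
By Step 1, the right-hand side of the equation is therefore $-d_+\hat a+O(m\mathcal A\,\ee^{-\lambda s})$. Integrate along incoming characteristics from $s=0$, using Lemmas \ref{duhamel} and \ref{layer} and $\lambda\le\frac14$. This yields $\mathcal A\le K+K\eta\mathcal A$. Hence $\mathcal A\le K$ independently of $s_1$, and \eqref{diff} follows.
\end{proof}

\begin{lemma}\label{limit}
As $s\to\infty$, the functions $a,b,w,e,f$ converge uniformly on $[\sqrt\mu,6]$, and $g,\kappa$ converge to constants. The errors are $O(\ee^{-\lambda s})$, and the limit does not depend on the solution. The limit is analytic in $y$, and $y-w$ has exactly one zero $y_0\in(\sqrt\mu,6)$.
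\end{lemma}

\begin{proof}
Apply Lemma \ref{contr} to a solution and its translates $s\mapsto s+\sigma$, $\sigma\ge0$. This gives convergence at the stated rate. The limit of $g$ is constant because $g=g(s-\xi)$. Applying Lemma \ref{contr} to two different solutions shows that their limits agree.

We use the same letters for the limit. It is Lipschitz in $y$ by \eqref{lay}, and it solves \eqref{sys} without the $s$-derivatives. The function $y-w$ is negative at $\sqrt\mu$ and positive at $6$. At any of its zeros, \eqref{src} gives
\[
n(1-w_y)\ge n-k-K\eta>0 .
\]
So there is exactly one zero $y_0$. Away from $y_0$, \eqref{sys} is a regular analytic system of ordinary differential equations.

Write $\Psi=-d_+a+\rr_+$. At $y_0$ we have $\Psi=0$, because $a$ is Lipschitz, and $\partial_a\Psi=-1+\vartheta b+O(\eta)<0$. Multiplying the $y$-derivatives by $n(y-w)$ turns the stationary system into an analytic vector field in the variables $(y,a,b,w,e,f)$. It has the form
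\[
(y-w)\,\mathcal V+\Psi\,\partial_a,
\]
with $\mathcal V$ analytic, and it vanishes at the point of the profile over $y_0$. The nonzero eigenvalues there are $n(1-w_y)>0$ and $\partial_a\Psi<0$, both simple. The parts $y<y_0$ and $y>y_0$ of the profile are orbits that tend to this rest point exponentially in backward time. They therefore form its one-dimensional strong unstable manifold, which is an analytic curve. Being a Lipschitz graph over $y$, this curve is an analytic graph.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Step 1:} (Existence up to the collapse). Take the maximal solution of Lemma \ref{local}. By (A2), the inequalities \eqref{boot} are strict at $s=0$. For small $\epsilon$, \eqref{better} improves them. By continuity, \eqref{boot} and the conclusions of Lemma \ref{C1} hold as long as the solution exists. In particular $U$ increases, so $T\le1/U_0$.

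Suppose that $s$ stays bounded on $[0,T)$. Then $R$ is bounded below, $\omega$ is bounded, and $h$ stays in a compact subset of $(0,1)$. By \eqref{boot} and \eqref{coef}, the functions $A,B,N,E$ are bounded. Integrating \eqref{smooth} along particle paths, from $t=0$ or from the shock, bounds $P$ and $S$, and then $v$. Thus $c$ is bounded above and below, and $v_r,P_r,S_r$ are bounded. This contradicts Lemma \ref{local}. Hence $R(t)\to0$.

The lower bound on $U$ follows from \eqref{signs}, and then $v_\sh,p_\sh\to\infty$ by \eqref{fullRH}. Formula \eqref{CCW} follows from \eqref{expand} and \eqref{better}. This proves (i).

\textbf{Step 2:} (Convergence). Let $\kappa_G$ be the limit of $\kappa$ in Lemma \ref{limit}. Since $h^2\to\mu/(1+\mu)$, \eqref{CCW} gives $\kappa_G=k\sqrt\mu+O(\mu|\log\mu|)$. Integrating $\kappa-\kappa_G$ in $s$, we find $UR^{\kappa_G}=\Theta+O(R^\lambda)$ with $\Theta>0$. In this step and the next, constants may depend on $\gamma$ and the data.

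With $x=r/R$, we have
\[
\partial_y\log x=\frac f{knw},\qquad \partial_yP=\frac{\gamma(a-b)}{2nw},\qquad \partial_y\log\rho=\frac{a-b}{2nw}+\frac g{ny},\qquad \frac vU=\frac{xe}k .
\]
On the shock $x=1$, while $\rho$ and $p/U^2$ converge at the rate $R^\lambda$ by \eqref{RH2} and \eqref{fullRH}. So $x$, $\rho$, $v/U$ and $p/U^2$ converge, uniformly in $y$ and at the rate $R^\lambda$, to analytic functions that do not depend on the solution.

The limit of $f$ is positive, since it is positive on the shock and solves a linear homogeneous equation. Hence the limit $x_\infty(y)$ has positive derivative. Let $x_0=x_\infty(y_0)$ and fix $x_G\in(x_0,x_\infty(6))$. Taking $x$ as the independent variable defines $(\bar\rho,\bar v,\bar p)$ and gives \eqref{conv}.

\textbf{Step 3:} (Identification of the limit). From $UR^{\kappa_G}\to\Theta$ we get $R^{1+\kappa_G}\sim(1+\kappa_G)\Theta\,(T-t)$. For $\delta>0$ and $t<0$, the rescaled flow
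\[
\big(\rho,\ \delta^{\kappa_G}v,\ \delta^{2\kappa_G}p\big)\big(\delta r,\ T+\delta^{1+\kappa_G}t\big)
\]
solves \eqref{euler}--\eqref{RH2} with counter-pressure $\delta^{2\kappa_G}p_\infty$. By \eqref{conv}, as $\delta\to0$ these flows converge locally uniformly in $1<r/R<x_G$, and so do their shock traces. Up to a constant rescaling of time and velocity, the limit is the self-similar flow of Definition \ref{defG}. It therefore solves \eqref{euler} weakly, hence classically, and it satisfies the shock conditions with $p_\infty=0$. On $x=x_0$ we have $\chi=1$, so this curve is an incoming characteristic. Thus $(\bar\rho,\bar v,\bar p)$ is a Guderley profile, and (ii) is proved.
\end{proof}

\begin{remark}\label{remG}
The limit profile satisfies $|a|\le K\eta$, $-2k-K\eta\le b\le K\eta$ and $0<g\le6\sqrt\mu$. If it is cut off beyond $x_G$ as in Remark \ref{remdata}, it gives admissible data satisfying (A1)--(A3) with $p_\infty=0$. Theorem \ref{thm1} therefore applies to all admissible data that differ from these by a small, compactly supported $C^1$ perturbation and a small counter-pressure. In this sense the Guderley flow is asymptotically stable, modulo its time translation and scaling symmetries.
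\end{remark}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{C1is} and \eqref{expand}, $U$ increases and $A,B,E$ are bounded by $K\omega$ as long as the solution exists. Since $X=\dif\log\rho_\sh/\dif s$ and $\gamma h^2\rho_\sh=1+O(h^2)$, \eqref{expand} and \eqref{box} give
\[
\frac{\dif\sqrt{\rho_\sh}}{\dif s}=\frac{k+a+O(h)}{\sqrt\gamma}\in\Big[\frac12,3\Big].
\]
Together with \eqref{isRH}, this is \eqref{logblow}. In particular, $h$ stays in a compact subset of $(0,1)$ while $s$ is bounded. The continuation argument in Step 1 of the previous proof now shows that $T\le1/U_0$ and $R(t)\to0$ as $t\to T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CEH} G. Chen, F. A. El-Katri and Y. Hu, \emph{Existence and singularity formation for the supersonic expanding wave of radially symmetric non-isentropic compressible Euler equations}, arXiv:2603.09199.

\bibitem{CLPZ} G.-Q. G. Chen, Q. Li, Y. Pu and Y. Zhang, \emph{An inverse problem for determining the piston speed from a given Lipschitz leading shock}, arXiv:2609.06317.

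\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller and V. Vicol, \emph{A new class of Euler explosions}, arXiv:2606.18152.

\bibitem{Chernyi} G. G. Chernyi, \emph{Introduction to Hypersonic Flow}, Academic Press, 1961.

\bibitem{CSV} G. Cialdea, S. Shkoller and V. Vicol, \emph{Classical Euler flows generate a strong Guderley imploding shock wave}, preprint, 2025.

\bibitem{Guderley} G. Guderley, \emph{Starke kugelige und zylindrische Verdichtungsst\"o\ss e in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse}, Luftfahrtforschung 19 (1942), 302--312.

\bibitem{HLZ} D. Hu, Q. Li and Y. Zhang, \emph{An inverse problem for multi-dimensional piston models with large velocity variations}, arXiv:2505.10209.

\bibitem{HuQu} D. Hu and A. Qu, \emph{Hypersonic flow onto a large curved wedge and the dissipation of shock wave}, arXiv:2409.10059.

\bibitem{JLS} J. Jang, J. Liu and M. Schrecker, \emph{On self-similar converging shock waves}, Arch. Ration. Mech. Anal. 249 (2025).

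\bibitem{JT1} H. K. Jenssen and C. Tsikkou, \emph{Amplitude blowup in radial isentropic Euler flow}, SIAM J. Appl. Math. 80 (2020), 2472--2495.

\bibitem{JT2} H. K. Jenssen and C. Tsikkou, \emph{Radially symmetric non-isentropic Euler flows: continuous blowup with positive pressure}, Phys. Fluids 35 (2023).

\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964), 611--613.

\bibitem{Lazarus} R. B. Lazarus, \emph{Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. 18 (1981), 316--371.

\bibitem{LiYu} T.-T. Li and W.-C. Yu, \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}, Duke University Mathematics Series V, 1985.

\bibitem{LSRBB} J. Luong, R. Spitzer, S. D. Ramsey, A. L. Bertozzi and R. Baty, \emph{Finite time implosions of the multidimensional compressible Euler equations with a finite far-field cutoff}, arXiv:2610.30331.

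\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022), 567--778 and 779--889.

\bibitem{Metivier} G. M\'etivier, \emph{Stability of multidimensional shocks}, in: Advances in the Theory of Shock Waves, Birkh\"auser, 2001, 25--103.

\bibitem{Morawetz} C. S. Morawetz, \emph{Contracting spherical shocks treated by a perturbation method}, Ph.D. thesis, New York University, 1951.

\bibitem{VDG} M. Van Dyke and A. J. Guttmann, \emph{The converging shock wave from a spherical or cylindrical piston}, J. Fluid Mech. 120 (1982), 451--462.

\bibitem{Welsh} R. L. Welsh, \emph{Imploding shocks and detonations}, J. Fluid Mech. 29 (1967), 61--79.

\bibitem{Whitham} G. B. Whitham, \emph{On the propagation of shock waves through regions of non-uniform area or flow}, J. Fluid Mech. 4 (1958), 337--360.

\bibitem{ZYZ} P. Zhou, H. Yu and X. Zhang, \emph{Shock solutions of a 3D spherical piston problem for the compressible Euler equations}, arXiv:2611.08260.

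\end{thebibliography}

\end{document}
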